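\documentclass[a4paper,12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{lmodern,amssymb,amsmath,amsthm,mathtools,geometry,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\IR}{\mathbb{R}}
\newcommand{\IE}{\mathbb{E}}
\newcommand{\IP}{\mathbb{P}}
\newcommand{\dd}{\mathfrak{d}}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}
\DeclarePairedDelimiter{\abs}{\lvert}{\rvert}
\numberwithin{equation}{section}

\begin{document}
\title[Negative association and concentration]{Negative association does not
imply sub-Gaussian concentration}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{concentration of measure, convex distance inequality, negative
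association, sampling without replacement}

\begin{abstract}
A conjecture of Mossel, recorded by Pemantle and Peres, asserts that Lipschitz
functions of $n$ negatively associated Bernoulli variables have sub-Gaussian
tails on the scale $\sqrt n$, as they do for independent variables and for
sampling without replacement. We disprove it. We construct negatively associated
fair bits and two events of probability $1/2-o(1)$ whose Hamming distance is
$n^{2/3-o(1)}$. The conjectured bound also fails for all larger deviations up to
$n^{1-o(1)}$.

Consequently, Talagrand's convex distance inequality and the concentration of
convex Lipschitz functions fail under negative association, by a power of $n$.
The proof rests on a criterion for the negative association of mixtures of
product measures.
\end{abstract}
\maketitle

\section{Introduction}

Among the notions of negative dependence, the one most widely used to obtain
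tail bounds is \emph{negative association}. A random vector
$X=(X_1,\ldots,X_n)$ is negatively associated if
\[
\Cov\big(f(X_I),g(X_J)\big)\le 0
\]
for all disjoint sets $I,J\subset\{1,\ldots,n\}$ and all increasing functions
$f,g$. Here $X_I=(X_i)_{i\in I}$, and ``increasing'' means coordinatewise
non-decreasing. The basic example, due to Joag-Dev and Proschan \cite{JP83}, is
sampling without replacement, i.\,e.\ the uniform distribution on a multislice.
Uniform spanning trees, determinantal measures and, more generally, all strongly
Rayleigh measures are negatively associated as well \cite{BBL09}.

For sums, negative association is as good as independence: the
Chernoff--Hoeffding bounds remain valid \cite{DR98,Sha00}. On the multislice,
much more is true. Sambale and Sinulis \cite{SS22} use modified log-Sobolev
inequalities to obtain a bounded differences inequality, concentration for convex
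functions and for polynomials, and a proof of Talagrand's convex distance
inequality. This raises the question whether such non-linear results are
consequences of negative association alone.

Let $d_H$ be the Hamming distance on $\{0,1\}^n$, and call $f$ \emph{Lipschitz}
if $\abs{f(x)-f(x')}\le d_H(x,x')$ for all $x,x'$. Mossel conjectured (see
\cite[Conjecture 1.1]{PP14}) that there are absolute constants $c_0,c>0$ such
that
\begin{equation}\label{eq:conj}
\IP\big(f(X)-\IE f(X)\ge t\big)\le c_0\exp\Big(-\frac{ct^2}{n}\Big),
\qquad t\ge0,
\end{equation}
for every negatively associated $X$ with values in $\{0,1\}^n$ and every
Lipschitz $f$.

Pemantle and Peres \cite{PP14} proved \eqref{eq:conj} under the stochastic
covering property, which includes strongly Rayleigh measures, and Garbe and
Vondr\'ak \cite{GV18} proved it under negative regression. For the stochastic
covering property, Hermon and Salez \cite{HS23} established a modified
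log-Sobolev inequality and Adamczak and Polaczyk \cite{AP21} a bounded
differences inequality with arbitrary weights. The latter paper also contains the
convex distance inequality for Bernoulli variables conditioned on their sum. All
these hypotheses involve the conditional distributions of $X$, and negative
association is not preserved under conditioning. Under negative association
alone, results are available for special functions, e.\,g.\ for the lower tail of
monotone submodular functions \cite{DLL25}. To our knowledge, \eqref{eq:conj} has
remained open. We show that it is false.

\subsection{Lipschitz functions}

Throughout, we write
\[
\varrho_n\coloneqq\frac{n^{2/3}}{(\log n)^{14}}.
\]
No attempt has been made to optimize the powers of the logarithm.

\begin{theorem}\label{thm:main}
For all sufficiently large $n$, there are a negatively associated random vector
$X$ in $\{0,1\}^n$ with $\IE X_i=1/2$ for all $i$ and sets
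$A,B\subset\{0,1\}^n$ such that
\[
\IP(X\in A)=\IP(X\in B)=\frac12-o(1),\qquad d_H(A,B)\ge2\varrho_n .
\]
Moreover, there is a Lipschitz function $f$ with $\IE f(X)=0$ and
\[
\IP\big(f(X)\ge\varrho_n\big)=\IP\big(f(X)\le-\varrho_n\big)=\frac12-o(1).
\]
\end{theorem}

In particular, $\Var f(X)\ge n^{4/3-o(1)}$, so that even the variance bound
$O(n)$ predicted by \eqref{eq:conj} fails. Restricting the conjecture to
increasing functions does not help. Indeed,
$x\mapsto(f(x)+\sum_ix_i)/2$ is increasing and Lipschitz, and
$\Var\sum_iX_i\le n/4$, so this function also fluctuates on the scale
$\varrho_n$.

One might still hope that \eqref{eq:conj} holds for large $t$. The next result
rules this out for almost the entire range.

\begin{theorem}\label{thm:tails}
For all sufficiently large $n$ and any $a\in[n^{2/3},n]$, there are a negatively
associated random vector $X$ in $\{0,1\}^n$ with $\IE X_i=1/2$ for all $i$ and a
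Lipschitz function $f$ such that
\[
\IP\Big(f(X)-\IE f(X)\ge\frac{a}{(\log n)^{14}}\Big)
\ge\frac13\exp\Big(-\frac{a^3}{n^2}\Big).
\]
\end{theorem}

Thus, up to logarithmic factors, no general tail bound can be better than
$\exp(-t^3/n^2)$. This contradicts \eqref{eq:conj} whenever $t\ge\varrho_n$ and
$t=o(n/(\log n)^{42})$.

\subsection{Convex distance and functional inequalities}

Recall Talagrand's convex distance \cite{Tal95},
\[
d_T(x,B)\coloneqq\sup_{\abs{\alpha}=1}\ \inf_{x'\in B}\
\sum_{i=1}^n\abs{\alpha_i}\mathbf 1_{\{x_i\ne x_i'\}},
\]
where $\abs{\cdot}$ is the Euclidean norm. For product measures and on the
multislice, the distance to a set of probability at least $1/3$ has sub-Gaussian
tails with absolute constants. Under negative association it can be polynomially
large.

\begin{corollary}\label{cor:convex}
Let $X$ and $B$ be as in Theorem \ref{thm:main}. Then
\[
\IP\Big(d_T(X,B)\ge\frac{n^{1/6}}{(\log n)^{14}}\Big)\ge\frac12-o(1).
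\]
Furthermore, there is a convex function $h\colon\IR^n\to\IR$ which is
$1$-Lipschitz with respect to $\abs{\cdot}$ such that both $\{h(X)=0\}$ and
$\{h(X)\ge n^{1/6}(\log n)^{-14}\}$ have probability at least $1/2-o(1)$.
\end{corollary}

The proofs in \cite{SS22,HS23} use local Markov chains with total jump rate
$O(n)$ whose modified log-Sobolev constants do not depend on the dimension. In
our example, no such chain even satisfies a dimension-free Poincar\'e inequality.

\begin{corollary}\label{cor:gap}
Let $Q$ be a Markov generator which is reversible with respect to the law of the
vector $X$ in Theorem \ref{thm:main}. If
$\sum_{x'}Q(x,x')d_H(x,x')^2\le n$ for all $x$, then the spectral gap of $Q$ is
at most $n^{-1/3}(\log n)^{28}$.
\end{corollary}

\subsection{Outline of the construction}

We bias all coordinates by means of a single hidden parameter $T$, which can be
recovered from $X$ even after many coordinates have been changed. Usually, such a
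parameter destroys negative association: if both $X_I$ and $X_J$ carry
information about $T$, it creates positive correlations between them. However, of
two disjoint sets only \emph{one} needs to be uninformative. We therefore borrow
the idea of secret sharing \cite{Sha79} and encode $T$ by noisy parity checks, so
that a set containing at most half of certain ``key'' coordinates learns very
little about it. The positive correlations that remain are small, and we cancel
them by negatively correlated Gaussian noise.

We do not know whether the exponent $2/3$ is optimal, and we prove no upper bound
for general negatively associated vectors. We also leave open what happens under
the additional assumption that $\sum_iX_i$ is constant.

\section{Negative association for mixtures of product measures}\label{sec:NA}

Let $V$ be a finite set and $\sigma(y)\coloneqq1/(1+e^{-y})$. For $y\in\IR^V$, we
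denote by $\mu_y$ the product measure on $\{0,1\}^V$ whose coordinates have means
$\sigma(y_v)$. Given $I\subset V$ and $f\colon\{0,1\}^I\to\IR$, we set
\[
F(y)\coloneqq\int f(x_I)\,d\mu_y(x),
\]
and $G$ is associated with $g\colon\{0,1\}^J\to\IR$ in the same way. Note that
$F$ is smooth with bounded derivatives and depends on $y_I$ only.

\begin{lemma}\label{lem:harnack}
Let $f$ be increasing. For any $v\in V$, the derivative $\partial_vF$ is a finite
linear combination with non-negative coefficients of functions of the form
\begin{equation}\label{eq:form}
y\mapsto\exp\Big(\sum_{u\in I}h_u(y_u)\Big),\qquad
\abs{h_u'}\le1,\quad\abs{h_u''}\le1.
\end{equation}
Moreover, if $\abs{y_v-y_v'}\le a_v$ for all $v$ and $\sum_va_v\le b$, then for
any $u\in V$,
\begin{equation}\label{eq:diff}
\max\big(\abs{F(y)-F(y')},\abs{\partial_uF(y)-\partial_uF(y')}\big)
\le e^b\sum_va_v\,\partial_vF(y).
\end{equation}
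\end{lemma}

\begin{proof}
For $v\notin I$ we have $\partial_vF=0$. For $v\in I$,
\[
\partial_vF(y)=\sigma(y_v)(1-\sigma(y_v))
\int\big(f(x_{I\setminus\{v\}},1)-f(x_{I\setminus\{v\}},0)\big)\,d\mu_y(x).
\]
The integrand is non-negative, and the logarithms of $\sigma$, $1-\sigma$ and
$\sigma(1-\sigma)$ have first and second derivatives bounded by $1$. This proves
the first claim. It follows that
\[
\abs{\partial_u\partial_vF}\le\partial_vF\qquad\text{and}\qquad
\partial_vF(y'')\le e^{\sum_w\abs{y_w''-y_w}}\,\partial_vF(y)
\]
for all $u,v$ and $y''$. Integrating $\nabla F$ and $\nabla\partial_uF$ along the
segment from $y$ to $y'$ yields \eqref{eq:diff}.
\end{proof}

Next we recall a covariance identity. Its Gaussian part is the interpolation
argument known from the study of associated normal variables, cf.\
\cite{Pit82,JPP83,HPS98}. Let $K$ be a finite set. For $z\in\{-1,1\}^K$, we write
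$z^k$ for $z$ with the $k$-th sign reversed, and we put
$\dd_k\Phi(z)\coloneqq z_k(\Phi(z)-\Phi(z^k))/2$.

\begin{lemma}\label{lem:cov}
Let $\xi$ be a centered Gaussian vector with covariance matrix $\Sigma$, and let
$Z$ be uniform on $\{-1,1\}^K$ and independent of $\xi$. Let $\Phi(\xi,z)$ and
$\Psi(\xi,z)$ be bounded and smooth in $\xi$ with bounded derivatives. Then
\[
\Cov\big(\Phi(\xi,Z),\Psi(\xi,Z)\big)=\int_0^1\IE\Big[
\sum_{u,v}\Sigma_{uv}\,\partial_u\Phi\,\partial_v\Psi
+\sum_k\dd_k\Phi\,\dd_k\Psi\Big]d\theta,
\]
where on the right-hand side the terms involving $\Phi$ are evaluated at
$(\xi,Z)$, and those involving $\Psi$ at a $\theta$-correlated copy
$(\xi^\theta,Z^\theta)$.
\end{lemma}

\begin{proof}
Let $\xi^\theta=\theta\xi+\sqrt{1-\theta^2}\,\tilde\xi$ for an independent copy
$\tilde\xi$ of $\xi$. Independently, let the pairs $(Z_k,Z_k^\theta)$ be i.i.d.\
with probability mass function $(1+\theta zz')/4$. The covariance is the
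difference between the values of $\IE\Phi(\xi,Z)\Psi(\xi^\theta,Z^\theta)$ at
$\theta=1$ and at $\theta=0$. Now differentiate in $\theta$. Gaussian integration
by parts gives the first sum, and the derivatives of the mass functions give the
second one.
\end{proof}

We now introduce the mixtures. Let $\tau>0$, and let
$s\colon\{-1,1\}^K\times[-\tau,\tau]\to\IR^V$ be smooth in its second argument.
We assume that
\begin{equation}\label{eq:bdd}
\abs{s_v(z,t)-s_v(z^k,t)}\le a_{vk},\qquad\sum_{v\in V}a_{vk}\le b
\end{equation}
for all $v,k,z,t$. The following quantity compares the effect of $t$ on the
coordinates in $J$ with the effect of raising all their biases.

\begin{definition}
The \emph{leakage} $\Lambda(J)$ of a set $J\subset V$ is the smallest
$\Lambda\in[0,\infty]$ such that
\[
\Big|\frac{\partial}{\partial t}\,\IE\,G\big(y+s(Z,t)\big)\Big|
\le\Lambda\sum_{v\in J}\IE\,\partial_vG\big(y+s(Z,t)\big)
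\]
for all increasing $g\colon\{0,1\}^J\to\IR$, all $y\in\IR^V$ and all
$\abs{t}\le\tau$. Here $Z$ is uniform on $\{-1,1\}^K$.
\end{definition}

\begin{proposition}\label{prop:NA}
Let $Z,W,\xi,\eta$ be independent, where $Z$ is uniform on $\{-1,1\}^K$, $W$ is
standard Gaussian, and $\xi,\eta$ are centered Gaussian vectors in $\IR^V$ with
\begin{equation}\label{eq:gauss}
\Cov(\xi_u,\xi_v)=-\frac{e^{2b}}4\sum_{k\in K}a_{uk}a_{vk},\qquad
\Cov(\eta_u,\eta_v)=-\kappa\qquad(u\ne v).
\end{equation}
Let $\omega>0$ and $T\coloneqq\tau\tanh(\omega W)$. Conditionally on these
variables, let $X$ have law $\mu_{\xi+\eta+s(Z,T)}$. If all leakages are finite
and
\begin{equation}\label{eq:crit}
\tau^2\omega^2\Lambda(I)\Lambda(J)\le\kappa
\qquad\text{for all disjoint }I,J\subset V,
\end{equation}
then $X$ is negatively associated.
\end{proposition}

\begin{proof}
Fix increasing functions $f,g$ on disjoint sets $I,J$. Let $\Phi$ and $\Psi$ be
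the functions $F$ and $G$ evaluated at $\xi+\eta+s(Z,T)$, and let $\bar\Phi$ and
$\bar\Psi$ be their conditional expectations given $(\eta,W)$. Since $X_I$ and
$X_J$ are independent given $(Z,W,\xi,\eta)$,
\begin{equation}\label{eq:total}
\Cov\big(f(X_I),g(X_J)\big)=\IE\Cov(\Phi,\Psi\mid\eta,W)+\Cov(\bar\Phi,\bar\Psi).
\end{equation}

To treat the first term, fix $(\eta,W)$ and apply Lemma \ref{lem:cov} to
$(\xi,Z)$. By \eqref{eq:diff} and \eqref{eq:bdd}, we have the pointwise bounds
\[
\abs{\dd_k\Phi}\le\frac{e^b}2\sum_{u\in I}a_{uk}\,\partial_u\Phi,\qquad
\abs{\dd_k\Psi}\le\frac{e^b}2\sum_{v\in J}a_{vk}\,\partial_v\Psi .
\]
As $I$ and $J$ are disjoint, the integrand in Lemma \ref{lem:cov} is therefore at
most
\[
\sum_{u\in I,v\in J}\Big(\Cov(\xi_u,\xi_v)+\frac{e^{2b}}4\sum_ka_{uk}a_{vk}\Big)
\partial_u\Phi\,\partial_v\Psi=0.
\]

For the second term, we apply Lemma \ref{lem:cov} to the Gaussian vector
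$(\eta,W)$, with no discrete variables. The function $\bar\Phi$ depends on $\eta$
only through $\eta_I$ and is increasing in $\eta$. Using the definition of the
leakage with $y=\xi+\eta$ and integrating over $\xi$, we obtain
\[
\abs{\partial_W\bar\Phi}\le\tau\omega\Lambda(I)\sum_{u\in I}\partial_u\bar\Phi .
\]
The same holds for $\bar\Psi$ and $J$. Hence, the integrand is at most
\[
\big(-\kappa+\tau^2\omega^2\Lambda(I)\Lambda(J)\big)
\Big(\sum_{u\in I}\partial_u\bar\Phi\Big)
\Big(\sum_{v\in J}\partial_v\bar\Psi\Big)\le0.
\]
So both terms in \eqref{eq:total} are non-positive.
\end{proof}

Gaussian vectors as in \eqref{eq:gauss} always exist. Indeed, given symmetric
weights $w_{uv}\ge0$, let $\zeta_{uv}=-\zeta_{vu}$ be standard Gaussians which are
independent for distinct unordered pairs. Then the variables
\begin{equation}\label{eq:laplace}
\sum_{v\ne u}\sqrt{w_{uv}}\,\zeta_{uv},\qquad u\in V,
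\end{equation}
have covariances $-w_{uv}$ and variances $\sum_{v\ne u}w_{uv}$.

\section{Proofs of the main results}\label{sec:proofs}

Let $m$ be large, and let $\Delta$ be an integer with $1\le\Delta\le m^{2/3}$.
All estimates below, including the $o(1)$ terms, are uniform in $\Delta$. We put
$\ell\coloneqq\log m$, let $D$ be the smallest even integer with $D\ge45\ell$,
and set
\begin{equation}\label{eq:par}
\delta\coloneqq\Delta^{-1/2},\quad\tau\coloneqq\delta\ell^{-11},\quad
\lambda\coloneqq2\log\ell,\quad\kappa\coloneqq\frac1{2m\ell},\quad
\omega^2\coloneqq\frac{\ell^{16}}{2m\delta^3}.
\end{equation}
The index set $V$ is the disjoint union of a set $K$ of $m$ \emph{keys} and a set
$S$ of $m$ \emph{signals}. To every signal we attach $\Delta$ sets of keys, which
we call \emph{blocks}. Blocks attached to different signals are regarded as
distinct.

\begin{lemma}\label{lem:design}
There are families $E_j$, $j\in S$, each consisting of $\Delta$ pairwise disjoint
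blocks $e\subset K$ of size $D$, such that with
$N_j\coloneqq\bigcup_{e\in E_j}e$ the following holds.
\begin{enumerate}
\item Every key lies in at most $3\Delta D$ of the sets $N_j$.
\item Any two keys lie together in at most $3D^2\sqrt\Delta$ of the sets $N_j$,
and in at most $3D$ blocks.
\item For any $U\subset K$ with $\abs{U}\le m/2$, at most $\abs{U}$ blocks $e$
satisfy $\abs{e\cap U}\ge3D/4$.
\end{enumerate}
\end{lemma}

Fix such families, as well as a sign $\varepsilon_e\in\{-1,1\}$ for every block.
For $z\in\{-1,1\}^K$, define
\[
\chi_e(z)\coloneqq\varepsilon_e\prod_{k\in e}z_k,\qquad
L_j(z)\coloneqq\delta\sum_{e\in E_j}\chi_e(z),
\]
and
\[
s_k(z,t)\coloneqq\lambda z_k\quad(k\in K),\qquad
s_j(z,t)\coloneqq t\tanh L_j(z)\quad(j\in S).
\]
The first condition in \eqref{eq:bdd} holds with $a_{kk}=2\lambda$,
$a_{jk}=2\tau\delta$ for $k\in N_j$, and $a_{vk}=0$ in all other cases. By Lemma
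\ref{lem:design} (1),
\begin{equation}\label{eq:beta}
\sum_{j\in S}a_{jk}\le\beta,\qquad\sum_{k\in K}a_{jk}\le\beta,\qquad
\text{where }\beta\coloneqq6D\ell^{-11}=o(1).
\end{equation}
Hence, all row and column sums of $(a_{vk})$ are bounded by
$b\coloneqq2\lambda+1$. Note that $e^b=O(\ell^4)$.

We realize $\xi$ and $\eta$ by \eqref{eq:laplace} and let $X$ be the vector from
Proposition \ref{prop:NA}. By \eqref{eq:beta}, we have
$\sum_{v\ne u}\sum_ka_{uk}a_{vk}\le b\beta$ for every $u\in V$, so that
\begin{equation}\label{eq:var}
\Var\xi_u\le e^{2b}b\beta=O(\ell^{-2}\log\ell)\le1/\ell,\qquad
\Var\eta_u\le1/\ell .
\end{equation}
Since $D$ is even, $s(-z,-t)=-s(z,t)$. Reversing the signs of $Z,W,\xi,\eta$
thus shows that
\begin{equation}\label{eq:sym}
X\text{ and }\mathbf 1-X\text{ have the same distribution,}
\end{equation}
where $\mathbf 1=(1,\ldots,1)$.

The core of the argument consists of two lemmas. The first one says that a
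minority of the keys reveals little about $T$, even in combination with all the
signals.

\begin{lemma}\label{lem:leak}
For any choice of the signs $\varepsilon_e$, we have $\Lambda(J)\le1$ for all
$J\subset V$, and $\Lambda(J)\le\delta\ell^5$ if $\abs{J\cap K}\le m/2$.
\end{lemma}

The second one says that the whole vector reveals the sign of $T$ in a robust
way. For $x\in\{0,1\}^V$, write $\hat x\coloneqq2x-\mathbf 1$, and let
\[
\varphi(x)\coloneqq\sum_{j\in S}\hat x_jL_j(\hat x_K),\qquad
r\coloneqq\tau m\ell^{-2},
\]
\[
A\coloneqq\{x:\varphi(x')>0\text{ for all }x'\text{ with }d_H(x,x')\le r\}.
\]
Both $\varphi$ and $A$ depend on the signs $\varepsilon_e$. We denote by $\IP_t$
the law of the model in which these signs are i.i.d.\ uniform, independent of
$(Z,\xi,\eta)$, and $T$ is replaced by the constant $t$.

\begin{lemma}\label{lem:sep}
We have $\IP_t(X\in A)=1-o(1)$, uniformly in $t\in[\tau/2,\tau]$.
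\end{lemma}

The three lemmas are proved at the end of the section. We first deduce the
results stated in the introduction.

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:tails}]
Let $a\in[n^{2/3},n]$, $m\coloneqq\lfloor n/2\rfloor$ and
$\Delta\coloneqq\lceil(m/a)^2\rceil$. For large $n$ we have
$1\le\Delta\le m^{2/3}$ and $a/(4m)\le\delta\le a/m$. By \eqref{eq:par},
\begin{equation}\label{eq:final}
r=m\delta\ell^{-13}\ge\frac{2a}{(\log n)^{14}},\qquad
\frac1{\omega^2}\le\frac{a^3}{n^2(\log n)^{15}}.
\end{equation}
If $n$ is odd, we append an independent fair bit to $X$ and ignore it in the
definition of $A$. This preserves negative association and \eqref{eq:sym}.

Of two disjoint sets $I,J\subset V$, at least one contains at most $m/2$ keys.
Lemma \ref{lem:leak} and \eqref{eq:par} therefore give
\[
\tau^2\omega^2\Lambda(I)\Lambda(J)\le\tau^2\omega^2\delta\ell^5=\kappa .
\]
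By Proposition \ref{prop:NA}, $X$ is negatively associated for every choice of
the signs, and $\IE X_i=1/2$ by \eqref{eq:sym}.

If $\omega W\ge1$, then $T\in[\tau/2,\tau]$. Thus, Lemma \ref{lem:sep} shows that
\begin{equation}\label{eq:PA}
\IP(X\in A)\ge(1-o(1))\,\IP(W\ge1/\omega)
\end{equation}
holds on average over the signs. We fix signs for which it holds.

Let $B\coloneqq\mathbf 1-A$. As $D$ is even, $\varphi(\mathbf 1-x)=-\varphi(x)$.
Hence $\varphi<0$ on $B$, which implies $d_H(A,B)>r$. The function
\[
f(x)\coloneqq\frac12\big(d_H(x,B)-d_H(x,A)\big)
\]
is Lipschitz and satisfies $f(\mathbf 1-x)=-f(x)$ as well as $f\ge r/2$ on $A$.
By \eqref{eq:sym}, $f(X)$ is symmetric and $\IP(X\in B)=\IP(X\in A)$.

For $a=n^{2/3}$ we have $1/\omega\to0$, and Theorem \ref{thm:main} follows from
\eqref{eq:final} and \eqref{eq:PA}. To obtain Theorem \ref{thm:tails}, note that
by Jensen's inequality, for any $x\ge0$,
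\[
\IP(W\ge x)=\IE\,\mathbf 1_{\{W\ge0\}}e^{-xW-x^2/2}
\ge\frac12e^{-x\sqrt{2/\pi}-x^2/2}\ge\frac12e^{-1/\pi}e^{-x^2},
\]
and that $e^{-1/\pi}/2>1/3$.
\end{proof}

\begin{proof}[Proofs of Corollaries \ref{cor:convex} and \ref{cor:gap}]
Choosing $\alpha_i=n^{-1/2}$ gives $d_T(x,B)\ge d_H(x,B)/\sqrt n$, which is at
least $2\varrho_n/\sqrt n$ on $A$. Next, let $h$ be the Euclidean distance to the
convex hull of $B$. It is convex, $1$-Lipschitz and vanishes on $B$. For
$x\in\{0,1\}^n$, the map $y\mapsto\sum_i\abs{x_i-y_i}$ is affine on $[0,1]^n$,
hence at least $d_H(x,B)$ on the convex hull of $B$. By the Cauchy--Schwarz
inequality, $h(x)\ge d_H(x,B)/\sqrt n$. This proves Corollary \ref{cor:convex}.

Finally, the function $f$ from Theorem \ref{thm:main} satisfies
$\Var f(X)\ge\varrho_n^2/2$, while its Dirichlet form is
$\frac12\IE\sum_{x'}Q(X,x')(f(X)-f(x'))^2\le n/2$. So the spectral gap is at most
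$n/\varrho_n^2$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:design}]
We use the standard random construction of expanders. Independently for each
$j\in S$, sample $\Delta D$ keys without replacement and cut the resulting
sequence into $\Delta$ blocks.

The three counts in (1) and (2) are binomial variables with means at most
\[
\Delta D,\qquad\frac{\Delta^2D^2}m\le D^2\sqrt\Delta,\qquad
\frac{\Delta D^2}m\le D,
\]
respectively. By the Chernoff bound, a binomial variable with mean at most $M$
exceeds $3M$ with probability at most $e^{-M}$. In all three cases
$e^{-M}\le e^{-D}\le m^{-45}$, so a union bound shows that (1) and (2) hold with
probability $1-o(1)$.

For (3), fix $U$ with $1\le\abs{U}=p\le m/2$. Conditionally on all other blocks,
a block is a uniform $D$-subset of a set of at least $m-\Delta D$ keys, of which
a proportion of at most $0.51$ belongs to $U$. By Hoeffding's inequality for
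sampling without replacement \cite{Hoe63}, it meets $U$ in at least $3D/4$ keys
with conditional probability at most $\exp(-2(0.24)^2D)\le m^{-5}$. There are at
most $m^2$ blocks. Therefore, (3) fails with probability at most
$\sum_{p\ge1}m^p\,m^{2p}\,m^{-5p}=o(1)$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:leak}]
Fix an increasing function $g$ on $\{0,1\}^J$, a vector $y\in\IR^V$ and
$\abs{t}\le\tau$. Write $G_v(z)\coloneqq\partial_vG(y+s(z,t))\ge0$. We have to
estimate
\begin{equation}\label{eq:dt}
\frac{\partial}{\partial t}\,\IE\,G(y+s(Z,t))
=\sum_{j\in J\cap S}\IE\big[\tanh(L_j(Z))\,G_j(Z)\big].
\end{equation}
Clearly, this yields $\Lambda(J)\le1$. From now on, let $\abs{J\cap K}\le m/2$.

For fixed $j$, the variables $\chi_e(Z)$, $e\in E_j$, are independent uniform
signs, and $\tanh L_j(Z)$ is centered. Revealing these signs one at a time gives
the martingale decomposition
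\[
\tanh L_j=\sum_{e\in E_j}\chi_eM_e,
\]
where $\abs{M_e}\le\delta$ and $M_e$ depends only on the blocks preceding $e$. In
particular, $M_e$ does not depend on the keys in $e$. Thus, \eqref{eq:dt} is the
sum of the terms
\[
R_e\coloneqq\IE\big[\chi_e(Z)M_e(Z)G_j(Z)\big],\qquad j\in J\cap S,\ e\in E_j .
\]
We call such a block $e$ \emph{exposed} if $\abs{e\cap J}\ge3D/4$, and
\emph{hidden} otherwise.

\smallskip
\emph{Exposed blocks.} Let $\mathcal E$ be any family of exposed blocks and
$U\coloneqq\bigcup_{e\in\mathcal E}(e\cap J)$. Then $\abs{U}\le m/2$, and Lemma
\ref{lem:design} (3) shows that $\abs{\mathcal E}\le\abs{U}$. By Hall's marriage
theorem, we may choose pairwise distinct keys $k(e)\in e$ for all exposed blocks.

The function $\chi_eM_e$ changes its sign when $z$ is replaced by $z^{k(e)}$.
Together with \eqref{eq:diff}, this gives
\[
\abs{R_e}\le\frac\delta2\,\IE\abs{G_j(Z)-G_j(Z^{k(e)})}
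\le\frac\delta2\,e^b\sum_{v\in J}a_{v,k(e)}\,\IE G_v(Z).
\]
As the $k(e)$ are distinct and the row sums of $(a_{vk})$ are at most $b$, we
arrive at
\begin{equation}\label{eq:exposed}
\sum_{e\text{ exposed}}\abs{R_e}\le\frac{\delta be^b}2\sum_{v\in J}\IE G_v(Z).
\end{equation}

\smallskip
\emph{Hidden blocks.} Let $e\in E_j$ be hidden and $P\coloneqq e\setminus J$, so
that $D/4<\abs{P}\le D$. Fix $z_k$ for $k\notin P$, and let $\IE_P$ denote
averaging over $z_P\in\{-1,1\}^P$. We claim that
\begin{equation}\label{eq:claim}
\Big|\IE_P\Big[G_j(z)\prod_{k\in P}z_k\Big]\Big|\le\delta^2\,\IE_PG_j(z).
\end{equation}
No key in $P$ belongs to $J$. By Lemma \ref{lem:harnack}, it therefore suffices
to prove \eqref{eq:claim} with $G_j$ replaced by $e^H$, where
\[
H(z)=\sum_{i\in J\cap S}\psi_i(L_i(z)),\qquad
\psi_i(x)\coloneqq h_i(y_i+t\tanh x),
\]
and the $h_i$ are as in \eqref{eq:form}. Note that $\abs{\psi_i'}\le\tau$ and
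$\abs{\psi_i''}\le\tau^2+\tau\le2\tau$.

By \eqref{eq:beta}, we have $\abs{H(z)-H(z^k)}\le\beta$ for $k\in P$. For
distinct $k,l\in P$, consider the mixed difference
\[
H(z)-H(z^k)-H(z^l)+H\big((z^k)^l\big).
\]
A signal $i$ contributes to it only if $k,l\in N_i$. In absolute value, its
contribution is at most $2\tau(2\delta)^2$ if $k$ and $l$ lie in different blocks
of $E_i$, and at most $4\tau\delta$ if they lie in the same block. By Lemma
\ref{lem:design} (2), the mixed difference is bounded by
\[
3D^2\sqrt\Delta\cdot8\tau\delta^2+3D\cdot4\tau\delta\le36D^2\tau\delta .
\]
Starting from $z_P=(1,\ldots,1)$ and reversing one sign at a time, we conclude
that $H=H_0+H_1$, where $H_0=\alpha_0+\sum_{k\in P}\alpha_kz_k$ with
$\abs{\alpha_k}\le\beta$ for $k\in P$, and
\[
\abs{H_1}\le\binom D2\,36D^2\tau\delta\le18D^4\ell^{-11}\delta^2\le\delta^2/4 .
\]
For the affine part, we have
\[
\Big|\IE_P\Big[e^{H_0}\prod_{k\in P}z_k\Big]\Big|
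=\prod_{k\in P}\abs{\tanh\alpha_k}\;\IE_Pe^{H_0}
\le\beta^{D/4}\,\IE_Pe^{H_0}\le m^{-11}\,\IE_Pe^{H_0}.
\]
Furthermore, $\abs{e^{H_1}-1}\le\delta^2/3$ and $e^{H_0}\le e^{1/4}e^H$. Since
$\delta^2\ge m^{-2/3}$, it follows that
\[
\Big|\IE_P\Big[e^H\prod_{k\in P}z_k\Big]\Big|
\le e^{1/4}\Big(m^{-11}+\frac{\delta^2}3\Big)\IE_Pe^H\le\delta^2\,\IE_Pe^H,
\]
which proves \eqref{eq:claim}.

As a function of $z_P$, the factor $\chi_eM_e$ equals $\prod_{k\in P}z_k$ times a
constant of modulus at most $\delta$. Hence, \eqref{eq:claim} gives
$\abs{R_e}\le\delta^3\,\IE G_j(Z)$. Each signal has $\Delta=\delta^{-2}$ blocks,
so
\begin{equation}\label{eq:hidden}
\sum_{e\text{ hidden}}\abs{R_e}\le\delta\sum_{j\in J\cap S}\IE G_j(Z).
\end{equation}
Adding \eqref{eq:exposed} and \eqref{eq:hidden} yields
$\Lambda(J)\le\delta(1+be^b/2)\le\delta\ell^5$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:sep}]
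Set $u\coloneqq\tau m/300$. We show that with $\IP_t$-probability $1-o(1)$,
\begin{equation}\label{eq:large}
\varphi(X)\ge u
\end{equation}
and
\begin{equation}\label{eq:robust}
\varphi(X)-\varphi(x')<u\qquad\text{for all }x'\text{ with }d_H(X,x')\le r.
\end{equation}
Together, these two statements imply $X\in A$.

To prove \eqref{eq:large}, let $\gamma\coloneqq\xi+\eta$, and let $\mathcal G$ be
the $\sigma$-field generated by $Z$, $\gamma$ and $X_K$. The signs
$\varepsilon_e$ are independent of $\mathcal G$. Given $\mathcal G$, the summands
$\hat X_jL_j(\hat X_K)$ of $\varphi(X)$ are independent, and each of them has
second moment $1$. Hence $\Var_t(\varphi(X)\mid\mathcal G)\le m$.

Let us compute the conditional mean. We have
$\chi_e(\hat X_K)=\pi_e\chi_e(Z)$, where
$\pi_e\coloneqq\prod_{k\in e}\hat X_kZ_k$ is $\mathcal G$-measurable. Given
$\mathcal G$, the $\chi_e(Z)$ are i.i.d.\ uniform signs, so by exchangeability
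\[
\IE_t\big[L_j(\hat X_K)\mid\mathcal G,L_j(Z)\big]=\rho_jL_j(Z),\qquad
\rho_j\coloneqq\frac1\Delta\sum_{e\in E_j}\pi_e\le1.
\]
Given $\mathcal G$ and the signs, $\hat X_j$ has mean
$\tanh((\gamma_j+t\tanh L_j(Z))/2)$. It follows that
$\IE_t[\varphi(X)\mid\mathcal G]=\sum_j\rho_j\Gamma(\gamma_j)$, where
\[
\Gamma(x)\coloneqq\IE\Big[L\Big(\tanh\frac{x+t\tanh L}2-\tanh\frac x2\Big)\Big]
\]
and $L$ is $\delta$ times a sum of $\Delta$ independent uniform signs.

By the mean value theorem, the integrand lies between $0$ and $tL\tanh L$, and it
is at least $(t/5)L\tanh L$ if $\abs{x}\le1$. Since $\IE L^2=1$ and
$\IE L^4\le3$, the Paley--Zygmund inequality gives $\IP(\abs{L}\ge1/2)\ge3/16$,
so that $1/25\le\IE L\tanh L\le1$. Thus $0\le\Gamma\le t$ everywhere and
$\Gamma\ge t/125$ on $[-1,1]$. Consequently,
\begin{equation}\label{eq:mean}
\IE_t[\varphi(X)\mid\mathcal G]
\ge t\Big(\frac1{125}\,\#\{j\in S:\abs{\gamma_j}\le1\}
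-\sum_{j\in S}(1-\rho_j)\Big).
\end{equation}
By \eqref{eq:var}, we have $\IP(\abs{\gamma_j}>1)\le2/\ell$ and
\[
\IP_t(\hat X_k\ne Z_k)=\IE\,\sigma(-\lambda-Z_k\gamma_k)
\le e^{-\lambda}\,\IE e^{-Z_k\gamma_k}\le2\ell^{-2}.
\]
The latter implies $\IE_t(1-\rho_j)\le4D\ell^{-2}=o(1)$. By Markov's inequality,
the right-hand side of \eqref{eq:mean} is at least $(1-o(1))\tau m/250$ with
probability $1-o(1)$. As $\tau m\ge m^{2/3}\ell^{-11}$ is much larger than
$\sqrt m$, Chebyshev's inequality now yields \eqref{eq:large}.

We turn to \eqref{eq:robust} and first consider $\IP_0$, under which $X$ is
independent of the signs. The polynomial $\varphi$ is a sum of monomials in
$\hat x$ with coefficients $\delta\varepsilon_e$, and every coordinate appears in
at most $3\Delta D$ of them. For fixed $x,x'$ with $d_H(x,x')\le r$, the
difference $\varphi(x)-\varphi(x')$ is therefore a linear combination of the
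$\varepsilon_e$ whose squared coefficients sum to at most
$3r\Delta D\cdot4\delta^2=12rD$. By Hoeffding's inequality and a union bound over
$x'$, the $\IP_0$-probability that \eqref{eq:robust} fails is at most
\[
(2m+1)^r\exp\Big(-\frac{u^2}{24rD}\Big)\le\exp(-c\,\tau m\ell)
\]
for an absolute constant $c>0$. Finally, passing from $0$ to $t$ changes each of
the $m$ signal biases by at most $\tau$. Since $\log\sigma$ and $\log(1-\sigma)$
are $1$-Lipschitz, we have $\IP_t\le e^{\tau m}\IP_0$. So under $\IP_t$,
\eqref{eq:robust} fails with probability at most
$\exp(\tau m-c\,\tau m\ell)=o(1)$.
\end{proof}

\end{document}
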